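# Exact Optimality of Majority Functions with Applications to the Majority Is Stablest Theorem and Kalai's Condorcet Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The noise stability of $f:\{\pm1\}^N\to\{\pm1\}$ is $\mathbb E[f\,T_\rho f]$, where $T_\rho$ is the noise operator. For balanced functions with influences at most $\tau$, the Majority Is Stablest theorem bounds it by $\frac2\pi\arcsin\rho$ plus an error that vanishes with $\tau$. We prove an exact form of this theorem. For every $\rho\in(0,1)$ and all large odd $n$, majority on $n$ bits is the unique stablest balanced function, in any dimension, whose influences do not exceed its own. The optimal error term is therefore $\rho\tau^2/(2\sqrt{1-\rho^2})+O(\tau^4)$. We also prove that, for every odd number of voters, majority maximizes the probability of avoiding Condorcet's paradox among transitive voting rules. The proofs use majorization and hypercontractivity to establish local optimality, and then pass to global optimality.

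## 1 Introduction

Equip $\{\pm1\}^N$ with the uniform measure, and write $f=\sum_S\hat f(S)x^S$ for the Fourier expansion of $f$. Let $T_\rho f(x)=\mathbb E f(Y)$, where the signs $Y_i$ are independent with means $\rho x_i$. We call $f$ *Boolean* if it is $\pm1$-valued, *balanced* if $\mathbb Ef=0$, and *transitive* if it is invariant under a transitive group of permutations of the coordinates.

**Definition 1.1.** The *noise stability* and the *influences* of $f$ are
$$\mathbf{Stab}_\rho[f]=\mathbb E[f\,T_\rho f]=\sum_S\rho^{|S|}\hat f(S)^2,\qquad \mathbf{Inf}_i[f]=\sum_{S\ni i}\hat f(S)^2 .$$

For odd $n$, let $\mathrm{Maj}_n=\operatorname{sgn}(x_1+\dots+x_n)$. Its influences and its first-level Fourier coefficients all equal
$$\tau_n=2^{1-n}\binom{n-1}{(n-1)/2}\sim\sqrt{\frac2{\pi n}} .$$
A *copy* of $\mathrm{Maj}_n$ is a function $\mathrm{Maj}_n(\pm x_{i_1},\dots,\pm x_{i_n})$ with distinct indices. As $n\to\infty$, $\mathbf{Stab}_\rho[\mathrm{Maj}_n]$ tends to $A(\rho):=\frac2\pi\arcsin\rho$.

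### 1.1 Related Problems

The Majority Is Stablest theorem states that balanced Boolean functions with influences at most $\tau$ satisfy $\mathbf{Stab}_\rho[f]\le A(\rho)+o(1)$ as $\tau\to0$. It was conjectured by Khot, Kindler, Mossel and O'Donnell [9] and proved by Mossel, O'Donnell and Oleszkiewicz [13]. Despite its name, it does not single out majority, since every balanced weighted majority with small weights has the same limit. This leaves the following problem.

**Problem 1.2.** What is the optimal error term in this theorem? Is majority an actual maximizer?

An earlier problem comes from social choice. Suppose that $n$ voters rank three candidates independently and uniformly, and that each pair of candidates is compared by a Boolean rule $f$. Kalai [8] showed that the outcome is rational, that is, not cyclic, with probability
$$\mathbf R[f]=\tfrac34-\tfrac34\mathbf{Stab}_{-1/3}[f].\tag{1}$$

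**Problem 1.3** (Kalai)**.** For odd $n$, does $\mathrm{Maj}_n$ maximize $\mathbf R[f]$ over transitive rules?

### 1.2 Related Works

The proof in [13] transfers Borell's Gaussian inequality [2] to the cube and gives the error $O(\log\log\frac1\tau/\log\frac1\tau)$. De, Mossel and Neeman [4] gave an inductive proof. Eldan, Mikulincer and Raghavendra [5] reduced the error to a small power of $\tau$. Recently, Yu [16] obtained the optimal quadratic order of the error for the first-level Fourier weight, which corresponds to $\rho\downarrow0$. Mossel and Neeman [12] showed that near-maximizers are close to halfspaces, and Buhai et al. [3] found the optimal exponent in that statement.

For Problem 1.3, Kalai [8] proved an upper bound of about $0.919$, whereas majority gives about $0.912$ for large $n$. It follows from [13] that majority is optimal up to $o(1)$. To our knowledge, neither the order of the error at a fixed $\rho\in(0,1)$ nor the exact optimality in either problem was known.

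### 1.3 Our Contributions

The following results answer Problem 1.2.

**Theorem 1.4.** For every $\rho_0\in(0,1)$ there is $n_0$ such that the following holds for all odd $n\ge n_0$ and $\rho\in(0,\rho_0]$. Let $f$ be a balanced Boolean function, and suppose that either

1. $f$ has any number of variables and $\max_i\mathbf{Inf}_i[f]\le\tau_n$, or
2. $f$ is a transitive function of $n$ variables.

Then $\mathbf{Stab}_\rho[f]\le\mathbf{Stab}_\rho[\mathrm{Maj}_n]$, with equality only for copies of $\mathrm{Maj}_n$.

**Corollary 1.5.** Fix $\rho\in(0,1)$. As $\tau\to0$, the supremum of $\mathbf{Stab}_\rho[f]$ over balanced Boolean functions with influences at most $\tau$ equals
$$\frac2\pi\arcsin\rho+\frac{\rho}{2\sqrt{1-\rho^2}}\,\tau^2+O(\tau^4).$$

We answer Problem 1.3 for all odd $n$.

**Theorem 1.6.** Let $n$ be odd and let $f:\{\pm1\}^n\to\{\pm1\}$ satisfy $\hat f(1)=\dots=\hat f(n)$, as every transitive rule does. Then $\mathbf R[f]\le\mathbf R[\mathrm{Maj}_n]$, with equality only for $f=\pm\mathrm{Maj}_n$.

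We follow the strategy that Yu [15] developed for dictator functions and the Courtade–Kumar conjecture. Near the candidate optimizer, a perturbation incurs a linear loss, while its quadratic gain is controlled by majorization and hypercontractivity. Distant functions are excluded through their first-level Fourier weight.

The new difficulty is that majority is not an isolated candidate, because all weighted majorities with small weights tie with it to leading order. We separate them by a majorization bound that is sharp to second order. Near-equality in this bound forces an odd number of nearly equal weights.

### 1.4 Organization

Section 2 collects preliminaries, and Section 3 proves the majorization bound. Sections 4 and 5 treat local and global optimality, respectively. Section 6 gives extensions. Technical lemmas are proved in Appendices A–F.

## 2 Preliminaries

Fix $\rho_0\in(0,1)$ and let $0<\rho\le\rho_0$. Put
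$$\sigma=\sqrt{1-\rho^2},\qquad\gamma=\sqrt{2/\pi},\qquad u_j=4^{-j}\binom{2j}j,\qquad\operatorname{sgn}0=0.$$
The constants $c,C>0$ and the symbols $O,o$ may depend on $\rho_0$ and on parameters declared fixed, but not on $\rho$ or the dimension. We write $g_k$ for the degree-$k$ part of $g$, and $\mathbf W_k[g]=\|g_k\|_2^2$. We use the hypercontractivity inequalities [14, Chapters 9–10]
$$\|T_rg\|_{1+1/r}\le\|g\|_{1+r},\qquad\|g_k\|_2\le3^{k/2}\|g\|_{4/3}.\tag2$$

To a unit vector $b\in\mathbb R^N$ we associate
$$L=\sum_ib_ix_i,\qquad h=\max_i|b_i|,\qquad\eta^2=\sum_ib_i^4\le h^2 .$$
For $f:\{\pm1\}^N\to[-1,1]$ we have
$$\mathbb E[fL]=\mathbb E|L|-\mathbb E\big[|f-\operatorname{sgn}L|\,|L|\big].\tag3$$
We measure the distance from $f$ to $\operatorname{sgn}L$ by
$$d_L(f)=\mathbb E\big[|f-\operatorname{sgn}L|\min(|L|,1)\big].$$

Fix $r\in[0,1)$, and let $Y$ be the noisy version of $x$ that defines $T_r$. By the Berry–Esseen theorem, $L(Y)$ is within Kolmogorov distance $Ch$ of $\mathcal N(rL(x),1-r^2)$, uniformly in $x$. We denote the density of $\mathcal N(0,1-r^2)$ by $p_r$.

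**Lemma 2.1.** Let $n$ be odd and $L_n=(x_1+\dots+x_n)/\sqrt n$.

1. We have $\mathbf W_1[\mathrm{Maj}_n]\ge2/\pi$, and $\mathbf W_3[\mathrm{Maj}_n]\ge1/(3\pi)$ if $n\ge3$. The stability $\mathbf{Stab}_\rho[\mathrm{Maj}_n]$ is strictly decreasing in $n$, and
$$\mathbf{Stab}_\rho[\mathrm{Maj}_n]=A(\rho)+\frac{\rho}{\pi\sigma n}+O\Big(\frac\rho{n^2}\Big),\qquad \mathbb E|L_n|=\sqrt n\,\tau_n=\gamma+\frac\gamma{4n}+O\Big(\frac1{n^2}\Big).\tag4$$
2. $T_\rho\mathrm{Maj}_n$ is an odd increasing function of $L_n$, and
$$|T_\rho\mathrm{Maj}_n|\ge\gamma\rho|L_n|\Big(1-\frac{\rho^2L_n^2}{3\sigma^2}\Big),\qquad|T_\rho\mathrm{Maj}_n|\ge c\rho\min(|L_n|,1).\tag5$$

The proof is in Appendix A. We need only the following qualitative form of the robust Majority Is Stablest theorem. A *halfspace* is a Boolean function of the form $\operatorname{sgn}(a_0+\sum_ia_ix_i)$.

**Theorem 2.2** ([12, Theorem 1.10])**.** Fix $\rho\in(0,1)$. Consider a sequence of balanced functions $g:\{\pm1\}^N\to[-1,1]$ with $\max_i\mathbf{Inf}_i[g]\to0$ and $\liminf\mathbf{Stab}_\rho[g]\ge A(\rho)$. Then there are halfspaces $\ell$ with $\mathbb E|g-\ell|\to0$.

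The next fact is known [11]. A short proof is in Appendix B.

**Lemma 2.3.** If a sequence of halfspaces satisfies $\mathbb E\ell\to0$ and $\max_i|\hat\ell(i)|\to0$, then $\liminf\mathbf W_1[\ell]\ge2/\pi$.

## 3 Majorization for Noisy Linear Forms

Majorization between random variables $V$ of equal mean amounts to comparing the functions $t\mapsto\mathbb E|V+t|$. In this section we bound this function near $t=0$ for $V=L(Y)$, with an error $o(t^2+h^2)$.

Write $\mathcal Fq(t)=\int q(y)e^{-ity}\,dy$. Call a continuous integrable function $q$ *band-limited* if $\mathcal Fq$ vanishes outside $[-\pi,\pi]$. The following local limit theorem is proved in Appendix C.

**Lemma 3.1.** Fix $r\in[0,1)$ and a band-limited $q$. As $h\to0$, uniformly in $b$, $x$ and $v\in\mathbb R$,
$$T_r\Big[q\Big(\frac{L+v}h\Big)\Big]=h\,p_r(rL+v)\int q+o(h).$$

Fix an even smooth function $\chi:\mathbb R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Define a smoothed sign function and a smoothed halfspace by
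$$\psi(y)=\frac1\pi\int\chi(t)\frac{\sin ty}t\,dt,\qquad F=\psi(L/h).$$
Then $\psi'$ is a Schwartz function with $\mathcal F\psi'=2\chi$. Hence $\int\psi'=2$ and $\int y\psi'=\int y^2\psi'=0$, and $\operatorname{sgn}-\psi$ decays faster than any power.

We also use the Beurling–Selberg majorant of $|y|$ (see [6, 10]),
$$B(y)=\frac4{\pi^2}\cos^2\frac{\pi y}2\,\Big(1+y\sum_{k\text{ odd}}\frac{\operatorname{sgn}k}{(y-k)^2}\Big),$$
which is entire of exponential type $\pi$. The partial fraction expansion of $\sec^2$ gives
$$\Delta(y):=B(y)-|y|=\frac4{\pi^2}\cos^2\frac{\pi y}2\,\Big(1-2|y|\sum_{j\ge0}\frac1{(|y|+2j+1)^2}\Big).$$
The last bracket is $|y|$ times the error of the midpoint rule for $\int_0^\infty(|y|+v)^{-2}dv$. Therefore
$$c\,\frac{1+\cos\pi y}{1+y^2}\le\Delta(y)\le\frac C{1+y^2}.\tag6$$
We have $\mathcal F\Delta(t)=2/t^2$ for $|t|\ge\pi$, and $\Delta$ vanishes at the odd integers. Poisson summation thus gives $\int\Delta=\frac4{\pi^2}\sum_{j\ge1}(-1)^{j+1}j^{-2}=\frac13$.

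Put $q_0(y)=B(y)-y\psi(y)$. This function is band-limited by the Paley–Wiener theorem. Also $\int q_0=\frac13$, because $\int y(\operatorname{sgn}y-\psi)=\frac12\int y^2\psi'=0$. Define the *lattice defect* of $b$ by
$$\kappa=h\,\mathbb E\Delta(L/h)\ge0 .$$
Lemma 3.1 with $r=0$ and $q=q_0$ gives
$$\mathbb E|L|-\mathbb E[LF]=\frac{\gamma h^2}6-\kappa+o(h^2).\tag7$$

**Proposition 3.2** (Majorization Bound)**.** Fix $r\in[0,1)$. As $h+|t|\to0$, uniformly in $b$, $x$ and $g:\{\pm1\}^N\to[-1,1]$,
$$T_r\big[(L+t)(g-F)\big]\le p_r(rL)\Big(t^2+\frac{h^2}3\Big)+o(t^2+h^2).$$

*Proof.* Let $q_1(y)=y\psi'(y)$. Since $(L+t)g\le|L+t|\le hB((L+t)/h)$,
$$\begin{aligned}(L+t)(g-F)&\le hq_0\Big(\frac{L+t}h\Big)+(L+t)\Big[\psi\Big(\frac{L+t}h\Big)-\psi\Big(\frac Lh\Big)\Big]\\&=hq_0\Big(\frac{L+t}h\Big)+\int_0^t\Big[q_1\Big(\frac{L+v}h\Big)+\frac{t-v}h\,\psi'\Big(\frac{L+v}h\Big)\Big]dv .\end{aligned}$$
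The functions $q_0,q_1,\psi'$ are band-limited, with integrals $\frac13,0,2$. Apply Lemma 3.1 to each of them, and use that $p_r$ is Lipschitz. ∎

The smoothed halfspace has Edgeworth expansions with no lattice terms. Let $\Theta(y)=\mathbb E\operatorname{sgn}(\rho y+\sigma Z)$, where $Z$ is standard normal. Then
$$\Big|\Theta(y)-\frac{\gamma\rho}\sigma y\Big|\le C\rho|y|\min(y^2,1),\qquad|\Theta(y)|\ge c\rho\min(|y|,1).\tag8$$

**Lemma 3.3.** As $h\to0$,

1. $\hat F(i)=\gamma b_i\big(1+b_i^2/3-\eta^2/4+O(h^4)\big)$;
2. $\|T_\rho F-\Theta(L)\|_2=O(\rho h^2)$;
3. $\mathbf{Stab}_\rho[F]=A(\rho)+\rho\eta^2/(3\pi\sigma)+O(\rho h^4)$.

The proof is in Appendix D.

## 4 Local Optimality of Majority

### 4.1 Functions Close to Majority

The following lemma shows that noise suppresses a small perturbation located away from the hyperplane $L=0$.

**Lemma 4.1.** Fix $r\in(0,1)$ and $C_0$. There are $\theta>0$ and $p>2$ such that the following holds. If $|g|\le C_0$, $d=\mathbb E[|g|\min(|L|,1)]$ and $h\le t\le1$, then
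$$\|T_r(g1_{|L|<t})\|_\infty\le Ct,\qquad\|T_r(g1_{|L|\ge t})\|_p\le C\sqrt d\,\big(\sqrt d/t\big)^\theta .$$

*Proof.* The first bound follows from the Berry–Esseen estimate. For the second, put $s=\sqrt r$, $q=1+s$, $p=1+1/s$ and $\theta=2/q-1$. For $j\ge0$, let $g^{(j)}$ be the restriction of $g$ to $\{2^jt\le\min(|L|,1)<2^{j+1}t\}$. Then $\|T_sg^{(j)}\|_\infty\le C2^jt$ and $\|T_sg^{(j)}\|_1\le d/(2^jt)$. By (2) and Hölder's inequality,
$$\|T_rg^{(j)}\|_p\le\|T_sg^{(j)}\|_q\le C(2^jt)^{-\theta}d^{(1+\theta)/2}.$$
Summing over $j$ completes the proof. ∎

**Theorem 4.2** (Local Optimality of Majority)**.** There is $\varepsilon=\varepsilon(\rho_0)>0$ with the following property. Let $m\le N$ be odd, and let $f:\{\pm1\}^N\to[-1,1]$ be balanced with $d:=d_{L_m}(f)\le\varepsilon/m$. Then
$$\mathbf{Stab}_\rho[f]\le\mathbf{Stab}_\rho[\mathrm{Maj}_m]-c\rho d .$$

*Proof.* Put $e=f-\mathrm{Maj}_m$. Since $e$ and $T_\rho\mathrm{Maj}_m$ have opposite signs,
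$$\mathbf{Stab}_\rho[f]-\mathbf{Stab}_\rho[\mathrm{Maj}_m]=-2\,\mathbb E\big[|e|\,|T_\rho\mathrm{Maj}_m|\big]+\mathbf{Stab}_\rho[e].\tag9$$
By (5), the first term is at most $-c\rho d$. We have $\mathbb Ee=0$ and $|L_m|\ge h=m^{-1/2}$. So Lemma 4.1 with $t=h$ gives
$$\mathbf{Stab}_\rho[e]\le\frac\rho{\rho_0}\|T_{\sqrt{\rho_0}}\,e\|_2^2\le C\rho d\,(md)^\theta .$$
It remains to take $\varepsilon$ small. ∎

### 4.2 Functions Close to a Weighted Majority

The neighborhood in Theorem 4.2 shrinks with $m$, so Theorem 2.2 does not place a competitor inside it. To bridge the gap, we describe the spectrum of a perturbation concentrated near $L=0$. The proof is in Appendix E.

**Lemma 4.3.** Consider a sequence of triples $(b,e,\omega)$, where $e$ is a function on the cube, $\omega>0$ and $h\to0$. Suppose that $\|T_re\|_2=O(\omega)$ for each fixed $r<1$, and $\|(Le)_k\|_2=o(\omega)$ for each fixed $k$. Then, along a subsequence, the limits $\lambda_k=\lim\mathbf W_k[e]/\omega^2$ exist, and there are $\beta_k\ge0$ such that
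$$\sum_k\lambda_kz^k=\frac1{\sqrt{1-z^2}}\sum_k\beta_kz^k,\qquad0\le z<1 .$$

**Theorem 4.4** (Second-Order Bound)**.** Consider a sequence of triples $(f,b,\rho)$, where $f$ is balanced and $[-1,1]$-valued, and its degree-one part is a multiple of $L$. Suppose that $h\to0$ and $D:=d_L(f)\to0$. Then, along a subsequence,
$$\mathbf{Stab}_\rho[f]\le A(\rho)+\frac{\rho(\eta^2+2h^2)}{3\pi\sigma}-c\rho(\kappa+D)+o(\rho h^2).$$

*Proof.* Put $\omega^2=h^2+D$ and $e=f-F$. Let $f^\flat$ equal $f$ on $\{|L|<\sqrt\omega\}$ and $\operatorname{sgn}L$ elsewhere. Put $e^\flat=f^\flat-F$ and $D^\flat=d_L(f^\flat)\le D$.

The decay of $\operatorname{sgn}-\psi$ and the Berry–Esseen estimate give
$$\mathbb E[|e|\min(|L|,1)]+\mathbb E|Le^\flat|=O(\omega^2),\qquad\mathbb E\big[|Le^\flat|\,1_{|L|\ge\sqrt\omega}\big]=o(\omega^2).\tag{10}$$
In particular, splitting at $|L|=\omega$ shows that $\|e\|_2\to0$. By (3) and (7),
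$$\mathbb E[Le^\flat]=\frac{\gamma h^2}6-(\kappa+D^\flat)+o(h^2).\tag{11}$$
For fixed $r$, Lemma 4.1 with $t=\omega$ and with $t=\sqrt\omega$ gives
$$\|T_re^\flat\|_p=O(\omega),\qquad\|T_r(e-e^\flat)\|_p=o(\omega).\tag{12}$$

*Step 1: the linear term.* The function $f-f^\flat$ has sign opposite to $L$. So Lemma 3.3(2), (8) and (10) give
$$2\,\mathbb E[e\,T_\rho F]\le\frac{2\gamma\rho}\sigma\mathbb E[Le^\flat]-c\rho(D-D^\flat)+o(\rho\omega^2).\tag{13}$$

*Step 2: a consequence of majorization.* Fix $r\in(0,1)$ and $K,\zeta>0$. Put $U=T_re^\flat$ and $P=p_r(rL)$. At each point $x$, apply Proposition 3.2 with $g=f^\flat$. Choose $t=U(x)/(2(P(x)+\zeta))$ if $|U(x)|\le K\omega$, and $t=0$ otherwise. Uniformly in $x$, this yields
$$U^2\,1_{|U|\le K\omega}\le4(P+\zeta)\Big(\frac{Ph^2}3-T_r(Le^\flat)\Big)+o(\omega^2).$$
We take expectations and move $T_r$ onto $P+\zeta$. By the Berry–Esseen estimate,
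$$4\,\mathbb EP^2\to\frac{\gamma^2}{\sqrt{1-r^4}},\qquad4\,T_rP\to\frac{2\gamma}{\sqrt{1-r^4}}\ \text{ uniformly on }\{|L|<\sqrt\omega\}.$$
By (10), the terms containing $\zeta$ contribute $O(\zeta\omega^2)$. By (12), $\mathbb E[U^21_{|U|>K\omega}]=O(K^{2-p}\omega^2)$. Since $K$ and $\zeta$ are arbitrary, (10)–(12) imply
$$\sqrt{1-r^4}\,\|T_re\|_2^2\le\frac{\gamma^2h^2}3-2\gamma\,\mathbb E[Le^\flat]+o(\omega^2)=2\gamma(\kappa+D^\flat)+o(\omega^2).\tag{14}$$

*Step 3: the quadratic term.* By (10) and Hölder's inequality,
$$\|Le\|_{4/3}\le\big\|e\min(|L|,1)\big\|_{3/2}\,\big\|1+|L|\big\|_{12}=O(\omega^{4/3}).$$
Together with (2) and (12), this shows that Lemma 4.3 applies. By (10) and (11), we may also assume that $2\gamma(\kappa+D^\flat)/\omega^2$ has a finite limit $\Lambda$. Then (14) gives $\sum_k\beta_kr^{2k}\le\Lambda$ for all $r<1$, so $\sum_k\beta_k\le\Lambda$.

Since $f$ is balanced and $F$ is odd, $\mathbb Ee=0$. By the hypothesis on $f$ and Lemma 3.3(1), $e_1$ is within $O(h^2)$ of a multiple of $L$ in $L^2$. Also $\mathbb E[Le]=o(\omega)$, so $\|e_1\|_2=o(\omega)$. Thus $\beta_0=\beta_1=0$.

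For a fixed $r\in(\sqrt{\rho_0},1)$ we have $\mathbf W_k[e]/\omega^2\le Cr^{-2k}$. Dominated convergence now gives
$$\mathbf{Stab}_\rho[e]=\frac{\omega^2}\sigma\sum_{k\ge2}\beta_k\rho^k+o(\rho\omega^2)\le\frac{2\gamma\rho^2}\sigma(\kappa+D^\flat)+o(\rho\omega^2).\tag{15}$$

Adding Lemma 3.3(3), (13) and (15), and substituting (11), we obtain
$$\mathbf{Stab}_\rho[f]\le A(\rho)+\frac{\rho(\eta^2+2h^2)}{3\pi\sigma}-\frac{2\gamma\rho(1-\rho)}\sigma(\kappa+D^\flat)-c\rho(D-D^\flat)+o(\rho\omega^2).$$
The negative terms absorb the error $o(\rho D)$. ∎

The next lemma identifies the vectors for which this bound is nearly maximal. It is proved in Appendix F.

**Lemma 4.5.** Consider a sequence of unit vectors $b\ge0$ with $h\to0$, $\eta/h\to1$ and $\kappa=o(h^2)$. Then, eventually, there are sets $M$ of odd size $m$ such that $\|b-1_M/\sqrt m\|_2=o(h)$ and $mh^2\to1$.

## 5 Global Optimality of Majority

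### 5.1 Arbitrary Correlation (Majority Is Stablest)

Call $f$ *$\delta$-regular* if $\sum_{S\ni i}(1-\delta)^{|S|}\hat f(S)^2\le\delta$ for all $i$. We prove a statement that contains both cases of Theorem 1.4.

**Theorem 5.1.** There is $\delta=\delta(\rho_0)>0$ such that the following holds for all odd $n\ge1/\delta$. Let $f:\{\pm1\}^N\to[-1,1]$ be balanced and $\delta$-regular, with $\max_i|\hat f(i)|\le\tau_n$. Then $\mathbf{Stab}_\rho[f]<\mathbf{Stab}_\rho[\mathrm{Maj}_n]$, unless $f$ is a copy of $\mathrm{Maj}_n$.

*Proof.* Suppose there is a sequence of counterexamples $(f,n,\rho)$ with $\delta\to0$, so that $n\to\infty$. We pass to subsequences freely. After negating some coordinates, the vector $a=(\hat f(i))_i$ is nonnegative.

*Step 1: $f$ is close to a weighted majority.* We claim that $\liminf\|a\|_2\ge\gamma$. If $\rho\to0$, this follows from
$$\gamma^2\rho\le\mathbf{Stab}_\rho[f]\le\rho\|a\|_2^2+\rho^2 .$$
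If $\rho\to\rho_*>0$, let $g=T_{\sqrt{1-\delta}}f$. Its influences are at most $\delta$, and $\mathbf{Stab}_{\rho_*}[g]=\mathbf{Stab}_\rho[f]+o(1)$. By Theorem 2.2, $\|g-\ell\|_2\to0$ for some halfspaces $\ell$. Lemma 2.3 applies to them, and the claim follows because $\mathbf W_1[f]\ge\mathbf W_1[g]$.

Put $b=a/\|a\|_2$. Then $h^2\le\tau_n^2/\|a\|_2^2\le(1+o(1))/n$. By (3) and the central limit theorem, $D=d_L(f)\le\mathbb E|L|-\|a\|_2\to0$.

*Step 2: the weights are nearly equal.* Comparing Theorem 4.4 with (4) gives
$$\frac1n+c(\kappa+D)\le\frac{\eta^2+2h^2}3+o\Big(\frac1n\Big).$$
Hence $nh^2\to1$, $\eta/h\to1$ and $\kappa+D=o(h^2)$. By Lemma 4.5, after relabeling the coordinates there is an odd $m\sim n$ such that the coefficient vector $b'$ of $L_m$ satisfies $\|b-b'\|_2=o(h)$.

*Step 3: $f$ is close to $\mathrm{Maj}_m$.* Let $\tilde f$ equal $f$ on $\{|L|\le1\}$ and $\operatorname{sgn}L$ elsewhere, and let $\tilde a$ be its vector of first-level coefficients. Then $\|f-\tilde f\|_1\le D$, so (2) gives $\|\tilde a-a\|_2\le CD^{3/4}=o(h)$. Consequently,
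$$\mathbb E[\tilde f(L_m-L)]=\langle\tilde a-a,\,b'-b\rangle-\tfrac12\|a\|_2\|b'-b\|_2^2=o(h^2).$$
By (3), (7), Lemma 3.3(1) and (4),
$$\mathbb E[\tilde fL]\ge\mathbb E|L|-D=\gamma\Big(1+\frac{\eta^2}{12}+\frac{h^2}6\Big)+o(h^2)=\mathbb E|L_m|+o(h^2).$$
Applying (3) to $\tilde f$ and $L_m$, we conclude that $d:=d_{L_m}(f)\le d_{L_m}(\tilde f)+D=o(1/m)$.

*Step 4: conclusion.* Theorem 4.2 now gives
$$\mathbf{Stab}_\rho[\mathrm{Maj}_n]\le\mathbf{Stab}_\rho[f]\le\mathbf{Stab}_\rho[\mathrm{Maj}_m]-c\rho d .$$
If $m\ge n$, then Lemma 2.1(1) forces $m=n$ and $d=0$. So $f=\mathrm{Maj}_n$, a contradiction.

If $m<n$, then (4) gives $d\le C(n-m)/n^2$. On the other hand, $\hat f(i)\le\tau_n$ and $\tau_{k+2}/\tau_k=k/(k+1)$. So (3) gives
$$c\,\frac{n-m}n\le\sqrt m\,(\tau_m-\tau_n)\le\mathbb E\big[|f-\mathrm{Maj}_m|\,|L_m|\big]\le d\ln n+O(n^{-2}).$$
In the last step we split at $|L_m|=\ln n$ and used Hoeffding's inequality. The two bounds on $d$ are incompatible for large $n$. ∎

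*Proof of Theorem 1.4.* In case 1, $|\hat f(i)|\le\mathbf{Inf}_i[f]\le\tau_n$ because $f$ is Boolean. Moreover, $f$ is $\delta$-regular once $\tau_n\le\delta$.

In case 2, $|\hat f(i)|=|\mathbb E[fL_n]|/\sqrt n\le\tau_n$. The $n$ sums that define regularity are equal, and their total is at most $\max_kk(1-\delta)^k\le1/\delta$. So $f$ is $\delta$-regular once $n\ge\delta^{-2}$. In both cases Theorem 5.1 applies. ∎

*Proof of Corollary 1.5.* If $\tau_{n+2}<\tau\le\tau_n$, the supremum lies between $\mathbf{Stab}_\rho[\mathrm{Maj}_{n+2}]$ and $\mathbf{Stab}_\rho[\mathrm{Maj}_n]$. Now use (4), which also gives $\tau^2=2/(\pi n)+O(n^{-2})$. ∎

### 5.2 Correlation at Most 1/3 (Kalai's Problem)

For small $\rho$ and equal first-level coefficients, the local and global bounds can be made explicit. Together they cover every odd $n$. We use the following result of Baillon, Cominetti and Vaisman [1]: a sum $V$ of independent $\{0,1\}$-valued variables satisfies
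$$\sqrt{\operatorname{Var}V}\,\max_j\mathbb P(V=j)\le0.469 .\tag{16}$$

**Theorem 5.2.** Let $n$ be odd and $0<\rho\le1/3$. Let $f:\{\pm1\}^n\to[-1,1]$ be an odd function with $\hat f(1)=\dots=\hat f(n)\ge0$. Then $\mathbf{Stab}_\rho[f]<\mathbf{Stab}_\rho[\mathrm{Maj}_n]$, unless $f=\mathrm{Maj}_n$.

*Proof.* The case $n=1$ is trivial. Let $n\ge3$, and suppose that $\mathbf{Stab}_\rho[f]\ge\mathbf{Stab}_\rho[\mathrm{Maj}_n]$. Put
$$L=L_n,\qquad e=f-\mathrm{Maj}_n,\qquad d=d_L(f),\qquad D_*=\mathbb E|eL|,$$
and let $W=\mathbf W_1[f]$ and $W^*=\mathbf W_1[\mathrm{Maj}_n]$. By (3), $e_1=-D_*L$ and $D_*=\sqrt{W^*}-\sqrt W$.

*The global bound.* Since $f$ is odd,
$$W+\rho^2(1-W)\ge W^*+\rho^2\,\mathbf W_3[\mathrm{Maj}_n].$$
By Lemma 2.1(1),
$$W^*-W\le\frac{\rho^2}{1-\rho^2}\Big(1-\frac2\pi-\frac1{3\pi}\Big)<0.0322 .$$
Hence $\sqrt W+\sqrt{W^*}>1.57$, and so $D_*<0.021$.

*The linear term in (9).* The function $y(1-y^2/24)$ increases on $[0,2.8]$, and $L$ takes a value in $[1,2.2]$. So Lemma 2.1(2) gives $|T_\rho\mathrm{Maj}_n|\ge\frac{23}{24}\gamma\rho\min(|L|,1)$. The linear term is therefore at most $-1.52\rho d$.

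*The first level of $e$.* We use the Cauchy–Schwarz and Hölder inequalities, together with $\mathbb E[|e|L^4]\le6$:
$$\mathbf W_1[e]=D_*^2\le d\;\mathbb E\big[|e|(|L|+L^2)\big]\le d\,\big(D_*+(6D_*^2)^{1/3}\big)\le0.16\,d .$$

*The higher levels of $e$.* Take $r=\sqrt3/2$, and let $(X,Y)$ be an $r$-correlated pair. Let $J$ be $1$, $\frac12$ or $0$ according as $|L(Y)|$ is smaller than, equal to or larger than $|L(X)|$.

Given $X$, the number of coordinates of $Y$ equal to $1$ has variance $n/16$. The possible values of $L(Y)$ carry total $J$-weight $\sqrt n\,|L(X)|$. So (16) gives $\mathbb E[J\mid X]\le1.876\min(|L(X)|,1)$. By the symmetry between $X$ and $Y$,
$$\mathbf{Stab}_r[e]\le2\,\mathbb E\big[|e(X)|\,|e(Y)|\,J\big]\le7.51\,d .$$
It follows that $\sum_{k\ge3}\rho^k\mathbf W_k[e]\le(\rho/r)^3\,\mathbf{Stab}_r[e]\le1.29\rho d$.

Since $e$ is odd, (9) now gives $0\le(-1.52+0.16+1.29)\rho d$. Hence $d=0$. ∎

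*Proof of Theorem 1.6.* Replacing $f$ by $-f$ if necessary, assume $\hat f(1)\ge0$. Split $f$ into its odd and even parts. Then
$$-\mathbf{Stab}_{-\rho}[f]=\mathbf{Stab}_\rho[f_{\rm odd}]-\mathbf{Stab}_\rho[f_{\rm even}]\le\mathbf{Stab}_\rho[f_{\rm odd}].\tag{17}$$
Apply Theorem 5.2 to $f_{\rm odd}$ with $\rho=1/3$, and use (1). Equality forces $f_{\rm odd}=\mathrm{Maj}_n$, and hence $f=\mathrm{Maj}_n$. ∎

## 6 Extensions

Theorem 5.1 also gives exact versions of two standard variants of the Majority Is Stablest theorem.

**Corollary 6.1.** Let $\delta,n,\rho$ be as in Theorem 5.1. Let $f,g:\{\pm1\}^N\to[-1,1]$ be $\delta$-regular, with first-level coefficients at most $\tau_n$ in absolute value.

1. If $f$ and $g$ are balanced, then $\mathbb E[f\,T_\rho g]\le\mathbf{Stab}_\rho[\mathrm{Maj}_n]$.
2. Whatever the mean of $f$, we have $\mathbf{Stab}_{-\rho}[f]\ge\mathbf{Stab}_{-\rho}[\mathrm{Maj}_n]$.

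*Proof.* Statement 1 follows by the Cauchy–Schwarz inequality. For Statement 2, apply Theorem 5.1 to $f_{\rm odd}$ and use (17). ∎

**Remark 6.2.** Our proof gives no explicit value of $n_0$ in Theorem 1.4. Some dependence on $\rho_0$ is necessary, since for fixed large $n$ and $\rho\uparrow1$, functions of tribes type are more stable than $\mathrm{Maj}_n$. We do not determine the optimal transitive rule for an even number of voters.

## Appendix A: Proof of Lemma 2.1

Write $n=2\nu+1$.

*Statement 1.* The Fourier expansion of majority [14, Theorem 5.19] gives $\mathbf W_k[\mathrm{Maj}_n]=\frac nku_ju_{\nu-j}u_\nu$ for $k=2j+1\le n$. Hence
$$\frac{\mathbf W_k[\mathrm{Maj}_{n+2}]}{\mathbf W_k[\mathrm{Maj}_n]}=1-\frac k{(n+1)(n+2-k)} .$$
So $\mathbf W_k[\mathrm{Maj}_n]$ decreases to $w_k=2u_j/(\pi k)$, the $k$th Taylor coefficient of $A$. In passing from $n$ to $n+2$, all the lost weight moves to level $n+2$. Thus the stability decreases strictly.

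Multiplying the ratios gives $\mathbf W_k[\mathrm{Maj}_n]=w_k\big(1+\frac k{2n}+O(k^2/n^2)\big)$ for $k\le n/2$. Since $\sum_kkw_k\rho^k=2\rho/(\pi\sigma)$, this proves (4).

*Statement 2.* The case $n=1$ is trivial, so let $n\ge3$. Take $2\nu$ signs with sum $2d$, and let $P_d$ be the probability that their noisy versions have sum zero. Changing $\sum_ix_i$ from $2d-1$ to $2d+1$ increases $T_\rho\mathrm{Maj}_n$ by $2\rho P_d$. By oddness, its value at $\sum_ix_i=s>0$ is $\rho\sum_{|d|<s/2}P_d$.

Write $\cos\alpha+i\rho\sin\alpha=Re^{i\beta}$, so that $R^2=\rho^2+\sigma^2\cos^2\alpha$. Fourier inversion gives
$$P_d=\frac1\pi\int_{-\pi/2}^{\pi/2}R^{2\nu}\cos(2d\beta)\,d\alpha .$$
Let $V$ be binomial with parameters $(\nu,\sigma^2)$. Expanding the powers of $R^2$ gives $P_0=\mathbb Eu_V\ge u_\nu=\tau_n$, and
$$\frac1\pi\int_{-\pi/2}^{\pi/2}R^{2\nu-2}\sin^2\alpha\,d\alpha=\frac{\mathbb E[u_{V-1}1_{V\ge1}]}{2\nu\sigma^2}\le\frac{P_0}{\nu\sigma^2}.$$
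Since $1-\cos2d\beta\le2d^2\sin^2\beta=2d^2\rho^2\sin^2\alpha/R^2$, we get $P_d\ge P_0\big(1-2d^2\rho^2/(\nu\sigma^2)\big)$. Summing over $d$,
$$T_\rho\mathrm{Maj}_n\ge\rho P_0s\Big(1-\frac{\rho^2(s^2-1)}{3\sigma^2(n-1)}\Big).$$
The first bound in (5) follows, because $(s^2-1)/(n-1)\le s^2/n$ and $\sqrt n\,\tau_n\ge\gamma$. The bracket is at least $\frac12$ for $s\le\max(1,c\sqrt n)$. Monotonicity in $s$ then gives the second bound. ∎

## Appendix B: Proof of Lemma 2.3

Normalize $\sum_{i\ge0}a_i^2=1$, add a uniform sign $x_0$, and put $S=\sum_{i\ge0}a_ix_i$. The first-level coefficients of $\operatorname{sgn}S$ are $\mathbb E\ell$ and the $\hat\ell(i)$. Let $\alpha=\max_i|a_i|$, and let $S'$ be $S$ with a largest term removed. The coefficient of the removed variable has absolute value $\mathbb P(|S'|\le\alpha)$.

Partition the remaining variables into at most $16\alpha^{-4}+1$ parts. Each part is either a singleton with $|a_i|>\alpha^2/4$ or a block with $\sum a_i^2\le\alpha^4/8$. By the fourth moment bound, all parts have sums of absolute value at most $\alpha$ with probability at least $5/8$.

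On this event, negating the parts one at a time leads from $S'$ to $-S'$ through the interval $[-\alpha,\alpha]$. Each intermediate sum has the same unconditional law as $S'$, so $\mathbb P(|S'|\le\alpha)\ge c\alpha^4$. Hence $\alpha\to0$. By the Cauchy–Schwarz inequality and the central limit theorem,
$$(\mathbb E\ell)^2+\mathbf W_1[\ell]\ge(\mathbb E|S|)^2\to2/\pi .\qquad∎$$

## Appendix C: Proof of Lemma 3.1

The left side equals $\frac h{2\pi}\int\mathcal Fq(ht)\,e^{itv}\varphi_x(t)\,dt$, where $\varphi_x$ is the characteristic function of $L(Y)$. We have
$$|\varphi_x(t)|=\prod_j\big(1-(1-r^2)\sin^2b_jt\big)^{1/2}\le\exp\Big(-c\sum_j\sin^2b_jt\Big).$$

Fix $\zeta>0$. For $|ht|\le\pi-\zeta$, the last expression is at most $e^{-c_\zeta t^2}$. For fixed $t$, we have $\varphi_x(t)-e^{itrL(x)-(1-r^2)t^2/2}\to0$ uniformly in $x$. By dominated convergence, this range gives the main term.

For the remaining range we use Jensen's inequality, in the manner of Haagerup [7]:
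$$\int_{|ht|\le\pi}|\varphi_x(t)|\,dt\le\sum_{j:\,b_j\ne0}b_j^2\int_{|b_jt|\le\pi}\exp\Big(-c\,\frac{\sin^2b_jt}{b_j^2}\Big)dt\le C .$$
Since $\mathcal Fq$ is continuous and vanishes at $\pm\pi$, the range $\pi-\zeta<|ht|\le\pi$ contributes $h$ times a quantity that tends to zero with $\zeta$. ∎

## Appendix D: Proof of Lemma 3.3

All frequencies below are at most $1/h$ in absolute value, so the products of trigonometric factors have Gaussian decay. We may therefore discard frequencies above $h^{-1/10}$ and use Taylor expansions on the rest.

*Statement 1.* We have
$$\hat F(i)=\frac1\pi\int\chi(ht)\,\frac{\tan b_it}t\prod_j\cos b_jt\,dt .$$
The integrand is $b_ie^{-t^2/2}\big(1+b_i^2t^2/3-\eta^2t^4/12+O(h^4(1+t^8))\big)$. Integration gives the claim.

*Statement 2.* We have $T_\rho F=\frac1\pi\int\chi(ht)R(t)\sin\beta(t)\,\frac{dt}t$, where
$$R(t)=\prod_j(1-\sigma^2\sin^2b_jt)^{1/2}=e^{-\sigma^2t^2/2}+O(h^2t^4e^{-ct^2}),$$
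$$\beta(t)=\sum_jx_j\arctan(\rho\tan b_jt)=\rho tL+\frac{\rho\sigma^2t^3}3\sum_jb_j^3x_j+O(\rho h^3|t|^5).$$
Also $\Theta(y)=\frac1\pi\int e^{-\sigma^2t^2/2}\sin(\rho ty)\,\frac{dt}t$. Therefore
$$|T_\rho F-\Theta(L)|\le C\rho\Big(h^2|L|+\Big|\sum_jb_j^3x_j\Big|+h^3\Big).$$
The claim follows from $\sum_jb_j^6\le h^4$.

*Statement 3.* Put $\varphi_j=\cos b_js\cos b_jt+\rho\sin b_js\sin b_jt$. By the Cauchy–Schwarz inequality, $|\varphi_j|\le e^{-cb_j^2(s^2+t^2)}$ for $|s|,|t|\le1/h$. The definition of $\psi$ gives
$$\frac{d}{d\rho}\mathbf{Stab}_\rho[F]=\frac1{\pi^2}\iint\chi(hs)\chi(ht)\sum_i\frac{\sin b_is\,\sin b_it}{st}\prod_{j\ne i}\varphi_j\,ds\,dt .$$
Let $Q=s^2+t^2-2\rho st$ and $H=\frac{1+\rho}2(s-t)^4+\frac{1-\rho}2(s+t)^4$. The integrand is
$$e^{-Q/2}\Big[1+\eta^2\Big(\frac Q2-\frac{s^2+t^2}6+\frac{H-3Q^2}{24}\Big)+O\big(h^4(1+Q)^4\big)\Big].$$
The weight $e^{-Q/2}$ has mass $2\pi/\sigma$. After normalization, the means of $Q$, $Q^2$, $s^2+t^2$ and $H$ are $2$, $8$, $2/\sigma^2$ and $12/\sigma^2$. So the derivative equals $\frac2{\pi\sigma}+\frac{\eta^2}{3\pi\sigma^3}+O(h^4)$. Integrating from $\mathbf{Stab}_0[F]=0$ gives the claim. ∎

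## Appendix E: Proof of Lemma 4.3

We use the standard creation and annihilation operators. Define $\mathsf Ux^S=\sum_{j\notin S}b_jx^{S\cup\{j\}}$. Multiplication by $L$ is $\mathsf U+\mathsf U^*$, and
$$(\mathsf U^*\mathsf U-\mathsf U\mathsf U^*)x^S=\Big(1-2\sum_{j\in S}b_j^2\Big)x^S .$$
On functions of degree at most $k$, the norm of $\mathsf U$ is at most $\sqrt{k+1}$. Hence, on functions of bounded degree and for fixed $j$,
$$\mathsf U^*\mathsf U^j=\mathsf U^j\mathsf U^*+j\,\mathsf U^{j-1}+O(h^2).\tag{18}$$

Define homogeneous functions $v_k$ of degree $k$ by the first of the mutually inverse formulas
$$v_k=\sum_{j\ge0}\frac{\mathsf U^{2j}e_{k-2j}}{2^jj!},\qquad e_k=\sum_{j\ge0}\frac{(-1)^j\,\mathsf U^{2j}v_{k-2j}}{2^jj!}.$$
Then $\|v_k\|_2=O(\omega)$ for fixed $k$. Since $(Le)_k=\mathsf Ue_{k-1}+\mathsf U^*e_{k+1}$, (18) gives, in $L^2$,
$$\mathsf U^*v_{k+1}=\sum_{j\ge0}\frac{\mathsf U^{2j}(Le)_{k-2j}}{2^jj!}+O(h^2\omega)=o(\omega).$$
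Also $\mathsf U^*v_0=0$. Repeated use of (18) now yields
$$\big\langle\mathsf U^{2i}v_{k-2i},\,\mathsf U^{2j}v_{k-2j}\big\rangle=1_{i=j}\,(2j)!\,\|v_{k-2j}\|_2^2+o(\omega^2).$$
Therefore $\mathbf W_k[e]=\sum_ju_j\|v_{k-2j}\|_2^2+o(\omega^2)$. Pass to a subsequence on which every $\beta_k=\lim\|v_k\|_2^2/\omega^2$ exists, and use $\sum_ju_jz^{2j}=(1-z^2)^{-1/2}$. ∎

## Appendix F: Proof of Lemma 4.5

Let $M=\{i:b_i\ge0.9h\}$, $m=|M|$ and $\xi=\sum_{i\notin M}b_i^2$. Since $0.19\,\xi\le1-\eta^2/h^2$, we have $\xi\to0$.

Let $w\ge0$ be the Fejér kernel with $\mathcal Fw(t)=(1-10|t|)_+$. By (6), $w(y)(1+\cos\pi y)\le C\Delta(y)$. The assumption on $\kappa$ therefore gives
$$\mathbb E\big[w(L/h)\big(1+\cos(\pi L/h)\big)\big]=o(h).$$
By Lemma 3.1, $\mathbb Ew(L/h)=h/\sqrt{2\pi}+o(h)$. With $\varphi(t)=\prod_i\cos b_it$, Fourier inversion now yields
$$\int\mathcal Fw(ht-\pi)\,\varphi(t)\,dt\to-\sqrt{2\pi}.\tag{19}$$

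Let $I=\{t:|ht-\pi|\le0.1\}$ and $t\in I$.

- For $i\in M$ we have $|b_it-\pi|<\pi/2$. So $\cos b_it<0$ and $|\cos b_it|\le e^{-(b_it-\pi)^2/2}$.
- For $i\notin M$ we have $0\le b_it\le2.92$. So $|\cos b_it|\le e^{-cb_i^2/h^2}$.

The quadratic polynomial $\sum_{i\in M}(b_it-\pi)^2$ has leading coefficient $1-\xi$. It attains its minimum $Q_*$ at some $t_*\ge\pi/h$. Hence
$$\int_I|\varphi|\le\sqrt{\frac{2\pi}{1-\xi}}\;\exp\Big(-\frac{Q_*}2-\frac{c\,\xi}{h^2}\Big).$$
Comparison with (19) shows that $Q_*\to0$ and $\xi=o(h^2)$.

In particular, eventually $\cos b_it>0$ for all $i\notin M$ and $t\in I$. So $\varphi$ has sign $(-1)^m$ on $I$, and (19) forces $m$ to be odd. Finally,
$$\Big\|b-\frac\pi{t_*}1_M\Big\|_2^2=\frac{Q_*}{t_*^2}+\xi=o(h^2).$$
Since $b$ is a unit vector, $\|b-1_M/\sqrt m\|_2=o(h)$. Comparing the largest coordinates gives $mh^2\to1$. ∎
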